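\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\po}{\partial\Omega}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Absolute continuity of optimal transport\\ on the boundary of convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the correspondence which the quadratic optimal transport map induces between the boundaries of two arbitrary bounded convex domains. If the densities are positive, continuous, and square Dini at the boundary, this correspondence preserves sets of surface measure zero in both directions, and its Jacobian and the reciprocal of its Jacobian belong to every $L^p$, $p<\infty$. The condition is exact: each concave modulus of continuity which violates it admits a singular example.
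\end{abstract}

\tableofcontents

\section{Introduction}

Given two bounded convex domains in $\R^n$ with positive continuous densities of equal mass, the map which carries one density to the other at least quadratic cost extends to a homeomorphism of the closed domains. It therefore sets up a correspondence between two rectifiable hypersurfaces. In this paper we find the exact modulus of continuity of the densities which forces this correspondence to respect surface measure. For conformal maps the analogous question is answered by the theorem of F. and M. Riesz.

When the data are smooth the map is a diffeomorphism up to the boundary, by the work of Delano\"e \cite{de}, Caffarelli \cite{c4} and Urbas \cite{ur}. The smoothness required for this was lowered by Chen, Liu and Wang \cite{clw}, and then by Collins and Tong \cite{ct}. On a general convex domain the map need not be Lipschitz, even for constant densities; see \cite{ct,cft}. It is, however, H\"older continuous with every exponent less than one, and its derivative is in every $L^p$. This was shown by Savin and Yu \cite{sy} in the plane for constant densities, by Collins and Tong in all dimensions for Dini densities, and by Chen, Li and Wang for continuous densities (see the account in \cite{sh}).

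These last estimates imply that the boundary correspondence preserves Hausdorff dimension. They leave open whether it preserves null sets, and our examples show that it may fail to. As far as we know, absolute continuity has been available only when the map is bi-Lipschitz. The result proved here appears to be new for constant densities on general convex domains, and also for the ball when the densities are not Dini continuous.

The answer is a quadratic condition, of the kind familiar from linear theory. Carleson \cite{ca} found that the square Dini condition on the dilatation governs the absolute continuity of the boundary values of a quasiconformal map. Fabes, Jerison and Kenig \cite{fjk} found the same threshold for elliptic measure. Dahlberg \cite{d} and Fefferman, Kenig and Pipher \cite{fkp} developed it into a perturbation theory, and in \cite{d} a vanishing quadratic condition yields a Poisson kernel in every $L^p$. Those theorems do not apply here. The relevant operator is the linearized Monge--Amp\`ere operator, which is not uniformly elliptic, and whose coefficients are the unknown second derivatives of the solution.

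Our proof compares the distance from a point to the first boundary with the distance from its image to the second. Both are approximate solutions of the linearized equation, and we estimate all moments of their quotient. From the linear theory we take the idea of absorbing a perturbation into a weighted energy at the cost of its square; energy estimates for the quotient of a solution and the distance appear in \cite{dlm}. Two features of the transport problem make this work. The curvature of a convex boundary contributes only integrable errors. Moreover, the oscillation of the densities can be arranged to act in a single direction, the normal to the target, which is exactly the direction that the degenerate energy controls.

Precise statements are given in the next section. Sections 3 and 4 contain the geometric and analytic preparations, Section 5 the proof of the main theorem, and Section 6 the examples.

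\section{Preliminaries}

Throughout, $n\ge2$ and $\Om,\Om^*\subset\R^n$ are bounded convex open sets. We write $\sigma,\sigma^*$ for the restrictions of $\mathcal H^{n-1}$ to their boundaries, and $\delta(x)=\operatorname{dist}(x,\po)$. An \emph{inner normal} at $Q\in\po$ is a vector $\nu\neq0$ such that $\nu\cdot(x-Q)\ge0$ for all $x\in\Om$.

\begin{defn}
Let $f\in C(\overline\Om)$ and $f^*\in C(\overline{\Om^*})$ be strictly positive, with equal integrals. The optimal map is the unique gradient $T=\nabla u$ of a convex function such that $T_\#(f\,dx)=f^*dy$ \textup{(Brenier \cite{b})}.
\end{defn}

These assumptions remain in force for the whole paper. Our starting point is the following theorem; see also \cite{js} and \cite[Section 2]{ct}.

\begin{thm}\label{caf}\cite{c2,c3}
The function $u$ is $C^1$ and strictly convex on $\overline\Om$. The map $T$ is a homeomorphism of $\overline\Om$ onto $\overline{\Om^*}$, it maps $\po$ onto $\po^*$, and $T^{-1}$ is the optimal map from $f^*$ to $f$. In the Alexandrov sense,
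\[
\det D^2u=F:=f/(f^*\circ T)\quad\text{in }\Om .
\]
\end{thm}

In particular $|T(A)|\simeq|A|$ for Borel sets $A\subset\Om$. Translating either domain only composes $T$ with a translation. The two kinds of regularity theorem mentioned in the introduction read as follows.

\begin{thm}\cite{clw,ct}
Suppose that both boundaries are $C^{1,1}$ and $F$ is Dini continuous, or that both boundaries are $C^{1,\beta}$, $\beta>0$, and $f,f^*$ are H\"older continuous. Then $u\in C^2(\overline\Om)$.
\end{thm}

\begin{thm}\label{known}\cite{ct}
If $f,f^*$ are Dini continuous, then $u\in C^{1,1-\ep}(\overline\Om)\cap W^{2,p}(\Om)$ for all $\ep\in(0,1)$ and $p<\infty$.
\end{thm}

Our hypothesis concerns only the way in which the densities approach their boundary values.

\begin{defn}
Let
\[
\omega_f(r)=\sup\{|f(x)-f(Q)|:\ Q\in\po,\ x\in\overline\Om,\ |x-Q|\le r\},
\]
define $\omega_{f^*}$ likewise, and set $\omega=\omega_f+\omega_{f^*}$. The densities are square Dini at the boundary if
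\begin{equation}\label{sd}
\int_0^1\omega(r)^2\,\frac{dr}r<\infty .
\end{equation}
\end{defn}

We can now state the main result. No regularity of the domains beyond convexity is assumed.

\begin{thm}\label{main}
Suppose that \eqref{sd} holds. Then $T_\#\sigma$ and $\sigma^*$ are mutually absolutely continuous, and $k=d(T_\#\sigma)/d\sigma^*$ satisfies
\[
k\in L^p(\sigma^*)\quad\text{and}\quad 1/k\in L^p(\sigma^*)\qquad\text{for every }p<\infty .
\]
\end{thm}

For $n=2$ this says that the boundary map and its inverse are in $W^{1,p}$ with respect to arc length, for every $p<\infty$. Neither the hypothesis nor the range of $p$ can be improved.

\begin{thm}\label{sharp}
Let $\varpi:[0,\infty)\to[0,\infty)$ be continuous, concave and nondecreasing, with $\varpi(0)=0$. Let $\Om=\Om^*=(0,\pi)\times(0,1)^{n-1}$ and $f^*=1$. There is a density $f$, with $\frac12\le f\le2$ and $|f(x)-f(x')|\le\varpi(|x-x'|)$, whose optimal map has the following properties.
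\begin{itemize}
\item[(a)] If $\int_0^1\varpi(r)^2\,dr/r=\infty$, then $T_\#\sigma$ and $\sigma^*$ are mutually singular on one face of $\Om^*$.
\item[(b)] If $\int_0^1\varpi(r)\,dr/r=\infty$, then $T_\#\sigma$ does not have a bounded density.
\end{itemize}
\end{thm}

Constants $c,C$ may depend on the domains, the densities and the exponents under discussion, but never on the parameters $r,t,\tau$. The symbols $\lesssim$ and $\simeq$ indicate inequalities up to such constants. We close the section with the two other results that we quote.

\begin{lemma}\label{int}\cite{c1}
For $p<\infty$ there is $\ep_p>0$ with the following property. Let $S$ be convex with $B_1\subset S\subset B_n$, and let $w\in C(\overline S)$ be convex, with $w=0$ on $\partial S$ and $|\det D^2w-1|\le\ep_p$. Then $|\min w|\simeq1$ and
\[
\|D^2w\|_{L^p(\{w<\frac12\min w\})}\le C(n,p).
\]
\end{lemma}

Together with Theorem \ref{caf}, this gives $u\in W^{2,p}_{\rm loc}(\Om)$ for all $p<\infty$. Since $u$ is convex and Lipschitz, it follows that $T\in W^{1,1}(\Om)$. The same statements hold for $T^{-1}$, and $DT^{-1}\circ T=(D^2u)^{-1}$ almost everywhere.

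\begin{lemma}\label{riesz}\cite[Chapter V, \S7]{z}
If $0\le\ep_j\le1$, the products $\prod_{j=1}^k(1+\ep_j\cos4^js)\,ds$ converge weakly to a positive measure on the circle. This measure is singular if $\sum\ep_j^2=\infty$.
\end{lemma}

\section{Distance functions on convex domains}

Assume that $0\in\Om$. Let $\gamma$ be the gauge of $\Om$, that is, the convex function, positively homogeneous of degree one, with $\Om=\{\gamma<1\}$. Then $\ell=1-\gamma$ is comparable to $\delta$ in $\Om$. For a Borel set $K\subset\po$ and $0<t\le\frac12$, polar coordinates give
\begin{equation}\label{polar}
|K_t|\simeq t\,\sigma(K),\qquad\text{where }K_t=\{(1-r)Q:\ Q\in K,\ 0<r<t\}.
\end{equation}
We smooth $\ell$ by Lieberman's construction \cite{l}. The point to retain is that convexity makes the second derivatives better than integrable.

\begin{lemma}\label{rho}
There are a concave Lipschitz function $\rho\in C^\infty(\Om)$ and $r_0>0$ such that:
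\begin{itemize}
\item[(i)] $\frac23\ell\le\rho\le\ell$;
\item[(ii)] $|\nabla\rho|\ge c$ on $\{\rho<r_0\}$, and every limit point of $\nabla\rho(x)$ as $x\to Q\in\po$ is an inner normal at $Q$;
\item[(iii)] $D^2\rho\in L^{3/2}(\Om)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\phi\ge0$ be an even mollifier supported in $B_\kappa$, where $\kappa\operatorname{Lip}\ell\le\frac12$, and put $G(x,s)=\int\ell(x-sy)\phi(y)\,dy$. This function is concave in $(x,s)$ and even in $s$. For $s>0$ it is smooth and $-\frac12\le\partial_sG\le0$. So for $x\in\Om$ the equation $s=G(x,s)$ has a unique positive root $\rho(x)$, which is smooth, Lipschitz, and satisfies (i). It is concave because $\{0\le s\le G(x,s)\}$ is convex.

Concavity gives $\rho(x')\le\rho(x)+\nabla\rho(x)\cdot(x'-x)$. Taking $x'=0$ yields the lower bound in (ii), with $r_0=\rho(0)/2$. Letting $x\to Q$ yields the rest of (ii).

Let $\mu=\Delta\gamma$, a positive measure which dominates the entries of $D^2\gamma$. Differentiating $\rho=G(x,\rho)$ twice, we find
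\[
|D^2\rho(x)|\lesssim\rho(x)^{-n}\mu\big(B(x,\kappa\rho(x))\big).
\]
Since $\gamma$ is Lipschitz, $\mu(B(x,r))\lesssim r^{n-1}$, and so $|D^2\rho|\lesssim1/\rho$. By homogeneity, $\mu(s\Om)=s^{n-1}\mu(\Om)$. Hence Fubini's theorem gives, for $t<\frac14$,
\[
\int_{\{t<\rho\le2t\}}|D^2\rho|\lesssim\mu\big(\Om\setminus(1-4t)\Om\big)\lesssim t .
\]
The integral of $|D^2\rho|^{3/2}$ over this layer is thus $O(t^{1/2})$. Summing over dyadic $t$ proves (iii).
\end{proof}

We denote by $\rho^*$ the corresponding function for $\Om^*$. The next lemma goes back to McMullen \cite{m}.

\begin{lemma}\label{roll}
Let $\Sigma_r$ be the set of points of $\po$ which lie on the boundary of an open ball of radius $r$ contained in $\Om$. Then $\sigma(\po\setminus\Sigma_r)\lesssim r$.
\end{lemma}

\begin{proof}
Let $B_R\subset\Om$. We may assume $r<R$. The convex set $K=\{x\in\Om:\delta(x)\ge r\}$ contains $(1-r/R)\overline\Om$. If $x\in\partial K$ and $Q\in\po$ is nearest to $x$, then $Q\in\Sigma_r$, and $x$ is the point of $K$ nearest to $Q$. Thus the nearest point projection onto $K$, which is $1$-Lipschitz, maps $\Sigma_r$ onto $\partial K$. Therefore
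\[
\sigma(\Sigma_r)\ge\mathcal H^{n-1}(\partial K)\ge(1-r/R)^{n-1}\sigma(\po).\qedhere
\]
\end{proof}

\section{Second derivatives and obliqueness}

We need the conclusion of Theorem \ref{known} for densities which are merely continuous. As we have said, this extension is due to Chen, Li and Wang. We include a short proof, so that our argument rests only on Theorem \ref{caf} and Lemma \ref{int}. It is based on a Gaussian form of the monotonicity formula of Collins and Tong \cite{ct}. Condition \eqref{sd} is not used in this section.

\begin{prop}\label{hol}
For every $\ep\in(0,1)$ and all $x,x'\in\overline\Om$,
\[
(x-x')\cdot(Tx-Tx')\ge c_\ep|x-x'|^{2+\ep},\qquad |Tx-Tx'|\le C_\ep|x-x'|^{1-\ep}.
\]
\end{prop}

\begin{proof}
The second inequality follows from the first one applied to $T^{-1}$. To prove the first, normalize so that $x'=Tx'=0$ and $u(0)=0$. All constants, and all $o(\cdot)$ terms as $t\to0$, will be uniform in $x'$. Set
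\[
\psi(x)=x\cdot Tx,\qquad S_t=\{x\in\overline\Om:u\le t\},\qquad R(t)=\max_{S_t}|x|,
\]
\[
Z(t)=\int_\Om e^{-\psi/t},\qquad I(t)=\int_\Om|x|^2e^{-\psi/t},\qquad\langle h\rangle_t=\frac1{Z(t)}\int_\Om h\,e^{-\psi/t}.
\]

\emph{Step 1.} Convexity gives $\psi(x/2)\le u(x)\le\psi(x)$, and $S_{Kt}\subset KS_t$ for $K\ge1$. Also, if $x_1\in S_t$ and $|x_1|=R(t)$, then $|x|\ge R(t)/2$ on the subset $\frac34x_1+\frac14S_t$ of $S_t$. Consequently
\begin{equation}\label{elem}
Z(2t)\simeq Z(t)\simeq|S_t|,\qquad I(t)\gtrsim R(t)^2Z(t),\qquad|x|^2e^{-\psi/t}\lesssim R(t)^2e^{-\psi/2t}.
\end{equation}
Let $x_2+\mathcal E\subset S_t$ be the John ellipsoid, with $\mathcal E$ centered at $0$. Since $0\le u\le t$ on it, $T$ maps $x_2+\frac12\mathcal E$ into $2t\,\mathcal E^\circ$, where $\mathcal E^\circ$ is the polar ellipsoid. Hence $|\mathcal E|\lesssim t^n/|\mathcal E|$, and
\begin{equation}\label{vol}
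Z(t)\lesssim t^{n/2}.
\end{equation}

\emph{Step 2.} Put $\alpha=D^2u\,x\cdot x$ and $\beta=(D^2u)^{-1}T\cdot T$, so that $\psi^2\le\alpha\beta$ and $x\cdot\nabla\psi=\psi+\alpha$. Let $\mathbf n$ be the outer unit normal. Since $0\in\overline\Om$,
\[
\kappa(t):=\frac1{Z(t)}\int_{\po}(x\cdot\mathbf n)\,e^{-\psi/t}\,d\sigma\ge0 .
\]
Apply the divergence theorem to $xe^{-\psi/t}$ in $\Om$, and to $ye^{-\psi\circ T^{-1}/t}$ in $\Om^*$, where the boundary term is also nonnegative. After changing variables in the second identity we get
\begin{equation}\label{two}
\kappa(t)+t^{-1}\langle\psi+\alpha\rangle_t=n,\qquad t^{-1}\langle F(\psi+\beta)\rangle_t\le n\langle F\rangle_t .
\end{equation}
By strict convexity and compactness, $F=(1+o(1))F(0)$ on $\{\psi\le\sqrt t\}$. For $h\ge0$, \eqref{elem} gives
\[
\langle h\,\mathbf 1_{\{\psi>\sqrt t\}}\rangle_t\lesssim e^{-1/(2\sqrt t)}\langle h\rangle_{2t},
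\]
and $\langle\psi+\beta\rangle_{2t}\lesssim t$ by \eqref{two}. So we may cancel $F$ in \eqref{two} with an error $o(1)$. Adding the two relations, and using $t^{-1}\langle\psi\rangle_t=tZ'/Z$, we obtain
\[
0\le\mathcal D(t):=\kappa(t)+t^{-1}\langle\alpha+\beta-2\psi\rangle_t\le2n-4tZ'(t)/Z(t)+o(1).
\]
Write $L=\log(1/t)$ and integrate with respect to $ds/s$ over $(t,1)$. In view of \eqref{vol} and $Z(1)\simeq1$,
\begin{equation}\label{def}
\int_t^1\mathcal D(s)\frac{ds}s=o(L),\qquad\log Z(t)\ge-\frac n2L-o(L).
\end{equation}

\emph{Step 3.} The divergence theorem applied to $|x|^2xe^{-\psi/t}$ gives
\[
2tI'=(n+2)I-\frac1t\int_\Om|x|^2(\alpha-\psi)e^{-\psi/t}-\int_{\po}|x|^2(x\cdot\mathbf n)e^{-\psi/t}d\sigma .
\]
Since $(\alpha-\psi)^2\le\alpha(\alpha+\beta-2\psi)$, \eqref{two} shows that both $t^{-1}\langle|\alpha-\psi|\rangle_t$ and $\kappa(t)$ are at most $\sqrt{n\mathcal D(t)}$. Hence, by \eqref{elem},
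\[
2tI'(t)/I(t)\ge n+2-C\sqrt{\mathcal D(2t)}.
\]
Integrate, and use \eqref{def} with the Cauchy--Schwarz inequality. This yields $\log I(t)\le-(\frac n2+1)L+o(L)$, and therefore $R(t)^2\lesssim I(t)/Z(t)\le t^{1-o(1)}$. Since $|x|\le R(\psi(x))$, the proposition follows.
\end{proof}

The passage to second derivatives is by Savin's covering argument \cite{s}.

\begin{cor}\label{w2p}
$D^2u\in L^p(\Om)$ for every $p<\infty$.
\end{cor}

\begin{proof}
Fix $0<\ep<1/(n+p)$. For $x\in\Om$ with $d=\delta(x)$ small, let $h=d^{2+\ep}$ and
\[
\tilde u(x')=u(x')-u(x)-Tx\cdot(x'-x).
\]
Proposition \ref{hol}, used with an exponent much smaller than $\ep$, gives
\[
B(x,d^{1+\ep})\subset\{\tilde u<h/2\},\qquad S:=\{\tilde u<h\}\subset B(x,d/2).
\]
Let $A$ be affine with $B_1\subset A(S)\subset B_n$. Its linear part has norm at most $nd^{-1-\ep}$. Since $F$ is uniformly continuous, Lemma \ref{int} applies to a positive multiple of $(\tilde u-h)\circ A^{-1}$, and the multiple is comparable to $1/h$. Thus
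\[
\int_{B(x,d^{1+\ep})}|D^2u|^p\lesssim(hd^{-2-2\ep})^p|S|\lesssim d^{n-p\ep}.
\]
The layer $\{d\le\delta\le2d\}$ is covered by $O(d^{1-n-n\ep})$ balls of this kind. It therefore contributes $O(d^{1-(n+p)\ep})$, which is summable over dyadic $d$.
\end{proof}

The normals at corresponding boundary points can be orthogonal, as they are at the corners of a square. We next show that this degeneracy is confined to a very small set. Define in $\Om$
\[
a=\nabla\rho,\qquad\xi=(\nabla\rho^*)\circ T,\qquad\theta=a\cdot\xi .
\]
These functions are bounded and continuous.

\begin{lemma}\label{obl}
Let $\mathcal G_\tau$ be the set of $Q\in\po$ at which $\liminf_{x\to Q}\theta(x)>3\tau$. Then $\mathcal G_\tau$ is relatively open, and $\sigma(\po\setminus\mathcal G_\tau)\le C_m\tau^m$ for every $m\ge1$.
\end{lemma}

\begin{proof}
Openness is clear. Let $0<r\le1$ and $Q\in\Sigma_r$. Let $\nu$ be the unit inner normal at $Q$, which is unique, and let $\nu^*$ be any unit inner normal to $\Om^*$ at $TQ$. We claim that, for every $\ep>0$,
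\begin{equation}\label{ang}
\nu\cdot\nu^*\ge c_\ep r^\ep .
\end{equation}

Normalize so that $Q=TQ=0$, and suppose that $\nu\cdot\nu^*\le\kappa/2$ for some $0<\kappa\le\frac12$. Put $s=r\kappa/5$ and $x=s(\kappa\nu-\nu^*)$. Then $s/2\le|x|\le2s$ and $x\cdot\nu\ge s\kappa/2$. So $|x|^2<2r\,x\cdot\nu$, which means that $x\in B(r\nu,r)\subset\Om$. Since $\nu^*\cdot Tx\ge0$, Proposition \ref{hol} gives
\[
s^{2+\ep}\lesssim x\cdot Tx\le s\kappa|Tx|\lesssim\kappa s^{2-\ep}.
\]
Thus $\kappa\gtrsim(r\kappa)^{2\ep}$. As $\ep$ is arbitrarily small, this proves \eqref{ang}.

By Lemma \ref{rho}(ii), applied in both domains, $\liminf_{x\to Q}\theta(x)\ge c_\ep r^\ep$. Taking $\ep=1/m$, we see that $\Sigma_r\subset\mathcal G_\tau$ for $r=C_m\tau^m$ and small $\tau$. Lemma \ref{roll} completes the proof.
\end{proof}

\section{Absolute continuity of the boundary correspondence}

In this section \eqref{sd} is assumed. Let $U=F(D^2u)^{-1}$ be the cofactor matrix of $D^2u$, and write $|V|_U^2=UV\cdot V$. Set
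\[
H=\rho^*\circ T,\qquad z=H/\rho,\qquad N=\rho\nabla z=\nabla H-za .
\]
The function $z$ measures how much $T$ stretches the distance to the boundary. We have $\nabla H=D^2u\,\xi$, and the rows of $U$ are divergence free. Hence
\begin{equation}\label{id}
U\nabla H=F\xi,\qquad\dv(Ua)=\operatorname{tr}(UD^2\rho).
\end{equation}
Proposition \ref{hol} gives $z\le C_\ep\delta^{-\ep}$ for every $\ep>0$. Also $\nabla\xi=(D^2\rho^*\circ T)D^2u$. Therefore, by Corollary \ref{w2p} and Lemma \ref{rho}(iii),
\begin{equation}\label{neg}
U,\ z,\ N\in L^q(\Om)\ \text{ for all }q<\infty,\qquad\nabla a,\ \nabla\xi\in L^{5/4}(\Om).
\end{equation}
In particular, the product of one factor from the second group with any number of factors from the first is integrable. On compact subsets of $\Om$, the functions $z$ and $\xi$ are in $W^{1,q}$ for every $q<\infty$, which justifies the product rules used below.

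Theorem \ref{main} will follow from the next estimate. It matters that the power of $\tau$ does not depend on $m$.

\begin{prop}\label{mom}
For each integer $m\ge1$ there are $\tau_m>0$ and $C_m$ such that
\[
\int_{\{\rho<t,\ \theta\ge3\tau\}}z^m\,dx\le C_m\tau^{-3}t\qquad\text{whenever }0<\tau\le\tau_m,\ \ 0<t\le\tau^2/2 .
\]
\end{prop}

The proof rests on two lemmas. Since $F$ is not differentiable, we have no control of the divergence of $U\nabla H=F\xi$. The first lemma replaces this field by a nearly parallel one whose divergence we do control. For a large fixed $C_0$, let
\[
\eta(r)=\omega(C_0r^{1/4})+r^{1/2}.
\]
This function is nondecreasing, and $\int_0^1\eta(r)^2dr/r<\infty$ by \eqref{sd}.

\begin{lemma}\label{field}
For small $\tau>0$ there is a continuous vector field $B$ on $\Om_\tau=\{0<\rho<\tau^2\}$ such that $|B|\le C$, $\|\dv B\|_{L^{5/4}(\Om_\tau)}\le C$, and, at the points where $\theta\ge2\tau$,
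\begin{equation}\label{B}
B=(1+\lambda)F\xi+b,\qquad|\lambda|\le C\eta(\rho),\qquad|b|\le C\rho .
\end{equation}
\end{lemma}

\begin{proof}
For $\tau^2<r_0$, consider on $\Om_\tau$ the field
\[
\xi_1=\xi+(2\tau-\theta)^+a/|a|^2 .
\]
It is continuous and satisfies $\xi_1\cdot a\ge2\tau$. By \eqref{neg} it is bounded in $L^\infty\cap W^{1,5/4}$, uniformly in $\tau$. Using a locally finite partition of unity and mollifiers, choose $\zeta\in C^\infty(\Om_\tau;\R^n)$ with
\[
|\zeta-\xi_1|\le\rho,\qquad\|\nabla\zeta\|_{L^{5/4}(\Om_\tau)}\le C .
\]
Since $\rho<\tau^2$, we have $\zeta\cdot a\ge\tau$ if $\tau$ is small.

The flow of $\zeta/(\zeta\cdot a)$ increases $\rho$ at unit rate, and its speed is at most $C/\tau$. So the flow line through $x$ meets each level set $\{\rho=s\}$, $0<s<\tau^2$, at a single point $\pi_s(x)$, which depends smoothly on $x$. As $s\to0$, $\pi_s$ converges uniformly to a map $\pi:\Om_\tau\to\po$, and
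\[
|x-\pi(x)|\le C\rho(x)/\tau\le C\rho(x)^{1/2}.
\]

Put $\tilde F=F\circ\pi$ and $B=\tilde F\zeta$. If $F_j$ are smooth and converge uniformly to $F$ on $\overline\Om$, the smooth functions $F_j\circ\pi_{1/j}$ are constant on flow lines and converge uniformly to $\tilde F$. Hence $\dv B=\tilde F\dv\zeta$ in the sense of distributions.

By Proposition \ref{hol}, $|Tx-T\pi(x)|\lesssim\rho(x)^{1/4}$, and $T\pi(x)\in\po^*$. It follows that $|\tilde F-F|\lesssim\eta(\rho)$. Finally, $\xi_1=\xi$ where $\theta\ge2\tau$, so \eqref{B} holds with $\lambda=\tilde F/F-1$ and $b=\tilde F(\zeta-\xi)$.
\end{proof}

For a locally integrable function $h$ on $\Om_\tau$, and almost every $t\in(0,\tau^2)$, write
\[
[h](t)=\int_{\{\rho=t\}}\frac h{|a|}\,d\mathcal H^{n-1}.
\]
Suppose that a vector field $V$ and its divergence are locally integrable. Testing with functions of $\rho$ and using the coarea formula, we see that $[V\cdot a]$ has a locally absolutely continuous representative, with
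\begin{equation}\label{slice}
[V\cdot a]'=[\dv V].
\end{equation}
We always use this representative.

Fix $m$, and let $p=m+1$. Choose a smooth function $0\le\chi\le1$ which vanishes on $(-\infty,2]$ and equals $1$ on $[3,\infty)$, and let $W=\chi(\theta/\tau)$. Then $\|\nabla W\|_{L^{5/4}}\le C/\tau$. Define
\[
X=W\big(pz^{p-1}B-(p-1)z^pUa\big),\qquad Y=W\rho z^pUa,
\]
\[
M=[X\cdot a],\qquad E=[Wz^p|a|_U^2],\qquad P=[Wz^{p-1}F\theta].
\]
Note that $E\ge0$, $P\ge0$ and $[Y\cdot a]=tE$.

\begin{lemma}\label{ode}
If $\tau$ is small, depending on $p$, there is a function $e\ge0$ with $\int_0^{\tau^2}e\,dt\le C/\tau$ such that, almost everywhere in $(0,\tau^2)$,
\begin{align}
M'&\ge-C_1\,\eta(t)^2E/t-e,\label{o1}\\
(tE)'&\le2M^++\tfrac14E+te,\label{o2}\\
pP&\le2\big(M+(p-1)E\big).\label{o3}
\end{align}
Here $C_1$ is independent of $\tau$.
\end{lemma}

\begin{proof}
By \eqref{id},
\[
\dv X=p(p-1)Wz^{p-2}\,\frac N\rho\cdot(B-zUa)+e_1,
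\]
where
\[
e_1=\nabla W\cdot\big(pz^{p-1}B-(p-1)z^pUa\big)+W\big(pz^{p-1}\dv B-(p-1)z^p\operatorname{tr}(UD^2\rho)\big).
\]
By \eqref{neg} and Lemma \ref{field}, $\|e_1\|_{L^1(\Om_\tau)}\le C/\tau$.

Where $W\ne0$, \eqref{B} holds, and $F\xi=U\nabla H=UN+zUa$. Therefore
\[
B-zUa=(1+\lambda)UN+\lambda zUa+b .
\]
We may assume that $|\lambda|\le\frac12$. The Cauchy--Schwarz inequality for the form $U$ then gives
\[
N\cdot(B-zUa)\ge\tfrac12|N|_U^2-|\lambda|\,z|a|_U|N|_U-C\rho|N|\ge-\tfrac12\lambda^2z^2|a|_U^2-C\rho|N| .
\]
This is the step at which the square in \eqref{sd} appears. We conclude that
\[
\dv X\ge-C_1\frac{\eta(\rho)^2}\rho\,Wz^p|a|_U^2-|e_1|-Cz^{p-2}|N| .
\]

Next, $N\cdot Ua=F\theta-z|a|_U^2$ by \eqref{id}. Hence
\begin{equation}\label{Y}
\dv Y=pWz^{p-1}F\theta-(p-1)Wz^p|a|_U^2+\rho e_2,
\end{equation}
where $e_2=z^p\big(\nabla W\cdot Ua+W\operatorname{tr}(UD^2\rho)\big)$ also has $L^1$ norm at most $C/\tau$. Set
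\[
e=\big[\,|e_1|+|e_2|+Cz^{p-2}|N|\,\big].
\]
Then \eqref{o1} follows from \eqref{slice}.

Where $W\ne0$ we have $\rho/\theta\le\rho/\tau\le\rho^{1/2}\le\eta(\rho)$. So \eqref{B} gives $B\cdot a=(1+O(\eta(\rho)))F\theta$ there. Since $M+(p-1)E=p[Wz^{p-1}B\cdot a]$, it follows that, for small $\tau$,
\[
pP\le(1+C\eta(t))\big(M+(p-1)E\big).
\]
This implies \eqref{o3}. Combined with \eqref{slice} and \eqref{Y}, it also gives
\[
(tE)'\le pP-(p-1)E+te\le(1+C\eta)M+C\eta(p-1)E+te,
\]
which is \eqref{o2} once $\eta(\tau^2)$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mom}]
Take $\tau_m<1$ so small that Lemma \ref{ode} applies and
\begin{equation}\label{small}
9C_1\int_0^{\tau_m^2}\eta(t)^2\frac{dt}t\le\frac12 .
\end{equation}
By \eqref{neg}, $\int_0^{\tau^2}|M|\,dt\le C$. Choose $t_1\in(\tau^2/2,\tau^2)$ with $|M(t_1)|\le C\tau^{-2}$. For $0<r\le t_1$ put
\[
A=|M(t_1)|+\int_0^{\tau^2}e\,dt\le C\tau^{-2},\qquad G(r)=A+C_1\int_r^{t_1}\eta(t)^2E(t)\frac{dt}t .
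\]
Then $M^+\le G$ by \eqref{o1}.

By \eqref{neg} and H\"older's inequality, $\int_0^tE\le C_\ep t^{1-\ep}$ for every $\ep>0$. This has two consequences. First, $\liminf_{t\to0}t^{3/4}E(t)=0$. Second, for $0<\ep\le\frac12$,
\[
K_\ep:=\sup_{0<r\le t_1}r^\ep G(r)<\infty .
\]
Inequality \eqref{o2} gives $(t^{3/4}E)'\le2t^{-1/4}G+t^{3/4}e$. Integrating from $0$, we obtain
\begin{equation}\label{E}
E(t)\le2t^{-3/4}\int_0^tr^{-1/4}G(r)\,dr+A\le9K_\ep t^{-\ep}.
\end{equation}
Insert this in the definition of $G$. By \eqref{small},
\[
r^\ep G(r)\le A+9C_1K_\ep\int_r^{t_1}\eta(t)^2\Big(\frac rt\Big)^\ep\frac{dt}t\le A+\frac12K_\ep .
\]
Thus $K_\ep\le2A$. Letting $\ep\to0$, we get $M\le G\le2A$ on $(0,t_1)$, and $E\le18A$ by \eqref{E}. Now \eqref{o3} shows that $P\le C\tau^{-2}$. Since $\theta\ge2\tau$ where $W\ne0$, we conclude that $[Wz^m]\le C\tau^{-3}$ almost everywhere on $(0,t_1)$. It remains to integrate in $t$.
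\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S\subset\po^*$ be a Borel set, and let $O\supset S$ be relatively open in $\po^*$. Fix an integer $m\ge4$ and $0<\tau\le\tau_m$. Let $K$ be a compact subset of $T^{-1}(S)\cap\mathcal G_\tau$, and consider the sets $K_t\subset\{\rho<t\}$ of \eqref{polar}.

If $t$ is small enough, then $\theta>3\tau$ on $K_t$, and the radial projection of $T(K_t)$ to $\po^*$ is contained in $O$. By Proposition \ref{mom} and Chebyshev's inequality,
\[
|K_t\cap\{z>1/\tau\}|\lesssim\tau^{m-3}t .
\]
On the rest of $K_t$ we have $H<t/\tau$. So $T$ maps that part into $O_{2t/\tau}$, the set defined as in \eqref{polar} for the domain $\Om^*$. Since $T$ preserves volume up to a bounded factor,
\[
|K_t\cap\{z\le1/\tau\}|\lesssim\tau^{-1}t\,\sigma^*(O).
\]
Adding these bounds and dividing by $t$ gives $\sigma(K)\lesssim\tau^{m-3}+\tau^{-1}\sigma^*(O)$. Take the supremum over $K$ and the infimum over $O$, and use Lemma \ref{obl}. We arrive at
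\[
\sigma(T^{-1}S)\le C_m\big(\tau^{m-3}+\tau^{-1}\sigma^*(S)\big),\qquad0<\tau\le\tau_m .
\]
If $\sigma^*(S)=0$, let $\tau\to0$. If $\sigma^*(S)$ is small and positive, take $\tau=\sigma^*(S)^{1/(m-2)}$. As $m$ is arbitrary, we have proved the first of the inequalities
\begin{equation}\label{fin}
\sigma(T^{-1}S)\le C_\ep\,\sigma^*(S)^{1-\ep},\qquad\sigma^*(S)\le C_\ep\,\sigma(T^{-1}S)^{1-\ep},\qquad0<\ep<1 .
\end{equation}
The second follows by interchanging the domains, since the hypotheses are symmetric.

So the two measures are mutually absolutely continuous. Applying \eqref{fin} to $S=\{k>\Lambda\}$ and to $S=\{k<1/\Lambda\}$, we find
\[
\sigma^*(\{k>\Lambda\})\lesssim\Lambda^{-1/\ep},\qquad\sigma^*(\{k<1/\Lambda\})\lesssim\Lambda^{1-1/\ep}.
\]
Hence $k$ and $1/k$ belong to every $L^p(\sigma^*)$ with $p<\infty$.
\end{proof}

\section{Sharpness of the square Dini condition}

We now prove Theorem \ref{sharp}. Riesz products are a standard source of examples for elliptic measure; see \cite{fkp}. Here we realize such a product as the boundary Jacobian of an optimal map, by means of the partial Legendre transform. It is enough to treat $n=2$, since we may then take the product with the identity map of $(0,1)^{n-2}$.

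Let $\ep_j=c_0\varpi(8^{-j})$ for $j\ge0$, where $c_0>0$ is small enough that $\ep_0\le\frac13$ and will be decreased further below. In this section $C$ is an absolute constant. By concavity, $\ep_{j+1}\le\ep_j\le8\ep_{j+1}$. Put
\[
R_0=1,\qquad R_k(s)=\prod_{j=1}^k(1+\ep_j\cos4^js),\qquad\Delta_j=R_j-R_{j-1},
\]
and let $\mu$ be the weak limit of $R_k\,ds$. Then $\frac23\le R_j/R_{j-1}\le\frac43$, and $\Delta_j$ is a cosine polynomial with frequencies in $[\frac234^j,\frac434^j]$. We write $\Delta_j^{(l)}$ for its derivative of order $l$. For $l<0$ this means the iterated periodic primitive of mean zero.

\begin{lemma}\label{rp}
For $-2\le l\le3$ we have $|\Delta_j^{(l)}|\le C\ep_j4^{jl}R_j$. Moreover
\[
|R_k'|\le C4^kR_k,\qquad|R_k^{(l)}|\le C\ep_k4^{kl}R_k\quad(l=2,3).
\]
\end{lemma}

\begin{proof}
Translation by $s'$ changes the logarithm of the $i$-th factor by at most $\min(1,4^i|s'|)$. Hence $R_j(s+s')\le C(1+4^j|s'|)R_j(s)$. By the location of its frequencies, $\Delta_j^{(l)}$ is the convolution on $\R$ of $\Delta_j$ with a kernel bounded by $C4^{j(l+1)}(1+4^j|s'|)^{-3}$. Since $|\Delta_j|\le C\ep_jR_j$, the first assertion follows. For the others, sum over $j\le k$ using $R_j\le(\frac32)^{k-j}R_k$. When $l=2,3$, use also $\ep_j\le8^{k-j}\ep_k$; the resulting geometric series has ratio at most $\frac34$.
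\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\phi$ be smooth, with $\phi=1$ on $[0,1]$ and $\phi=0$ on $[2,\infty)$. On $[0,\pi]\times(0,1]$ define
\[
w(s,y)=\frac{s^2-y^2}2+\sum_{j\ge1}w_j,\qquad w_j=\Big(\Delta_j^{(-2)}(s)-\frac{y^2}2\Delta_j(s)\Big)\phi(4^jy).
\]
The sum is locally finite. In the strip $\Pi_k=\{4^{-k-1}\le y\le4^{-k}\}$, $k\ge0$,
\begin{equation}\label{strip}
w=\frac{s^2}2+\sum_{j=1}^k\Delta_j^{(-2)}-\frac{y^2}2R_k+w_{k+1}.
\end{equation}
By Lemma \ref{rp}, the derivatives of $w_{k+1}$ of order $l\le3$ are bounded in $\Pi_k$ by $C\ep_k4^{k(l-2)}R_k$. The same lemma therefore gives, in $\Pi_k$,
\begin{equation}\label{w}
\begin{gathered}
|w_{ss}-R_k|+|w_{yy}+R_k|\le C\ep_kR_k,\qquad|w_{sy}|\le CR_k,\\
|\nabla w_{ss}|\le C4^kR_k,\qquad|\nabla(w_{ss}+w_{yy})|\le C\ep_k4^kR_k .
\end{gathered}
\end{equation}
For small $c_0$, both $w_{ss}$ and $-w_{yy}$ are thus positive and comparable to $R_k$.

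We have $w_s(0,y)=0$, $w_s(\pi,y)=\pi$ and $w_y(s,1)=-1$. Since $R_k\le(\frac43)^k$, formula \eqref{strip} shows that, uniformly as $y\to0$,
\begin{equation}\label{lim}
w_y(s,y)\to0,\qquad w_s(s,y)\to\mu([0,s]).
\end{equation}
It follows that $(s,y)\mapsto(w_s,y)$ and $(s,y)\mapsto(s,-w_y)$ are diffeomorphisms of $\Om=(0,\pi)\times(0,1)$ onto itself. Define $u$ on $\Om$ by
\[
u(x,y)=sx-w(s,y),\qquad\text{where }x=w_s(s,y).
\]
Then
\[
\nabla u=(s,-w_y),\qquad u_{xx}=\frac1{w_{ss}}>0,\qquad f:=\det D^2u=-\frac{w_{yy}}{w_{ss}}>0 .
\]
So $u$ is convex, and $T=\nabla u$ is a diffeomorphism of $\Om$ which carries $f\,dx\,dy$ to Lebesgue measure.

We check the modulus of continuity of $f$. Write $f-1=-(w_{ss}+w_{yy})/w_{ss}$. In the variables $(s,y)$, the derivatives with respect to $(x,y)$ become $w_{ss}^{-1}\partial_s$ and $\partial_y-w_{sy}w_{ss}^{-1}\partial_s$. Since $R_k\ge(\frac23)^k$, \eqref{w} gives
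\[
|f-1|\le C\ep_k,\qquad|\nabla_{x,y}f|\le C\ep_k8^k\qquad\text{in }\Pi_k .
\]
Given $0<r\le1$, choose $k$ with $8^{-k}\le r<8^{1-k}$. On $\{y\le4^{-k}\}$ we have $|f-1|\le Cc_0\varpi(r)$. On $\{y>4^{-k}\}$, concavity of $\varpi$ gives $|\nabla f|\le Cc_0\varpi(r)/r$. Splitting a segment of length $r$ at the line $y=4^{-k}$, we see that $f$ oscillates on it by at most $Cc_0\varpi(r)$. The same bound holds for $r>1$, because $|f-1|\le Cc_0\varpi(1)$. For small $c_0$, the function $f$ therefore extends to $\overline\Om$ with the required bounds and modulus, and $T$ is its optimal map.

By \eqref{lim}, $T^{-1}(s,0)=(\mu([0,s]),0)$. Hence $T_\#\sigma=\mu$ on the bottom side of the rectangle. In case (a) we have $\sum\ep_j^2=\infty$, and $\mu$ is singular by Lemma \ref{riesz}.

In case (b) we have $R_k(0)=\prod_{j\le k}(1+\ep_j)\to\infty$. The frequencies of $R_k$ have size at most $\frac434^k$, and those of $\mu-R_k\,ds$ have size at least $\frac834^k$. So $R_k$ is the convolution of $\mu$ with a de la Vall\'ee Poussin kernel, whose $L^1$ norm is bounded independently of $k$. Since $\mu$ is even, it cannot have a bounded density on $[0,\pi]$.
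\end{proof}

\end{document}
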